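# The near-critical scaling limit of Ising interfaces: massive SLE₃, CLE₃ and CLE₁₆/₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Ising model on $\delta\mathbb Z^2$ at inverse temperature $\beta_c+\delta m(z)$, where the mass $m$ is bounded and continuous. We prove that the Dobrushin interface, the full nested ensemble of spin loops and the full ensemble of FK loops converge as $\delta\to0$. The limits are conformally covariant, and are limits of explicit exponential tilts of the critical ensembles. The curves larger than any fixed size have a law equivalent to the critical one, whereas the full ensembles for different masses are mutually singular. This proves two conjectures of Garban and Kupiainen. We also obtain the near-critical scaling limit of boundary spin correlations.

## 1. Introduction

Pham-Mariotti [PM], extending Galashin [Ga], gives a matrix formula for the boundary correlations of the $Z$-invariant Ising model with elliptic modulus $k$. His last section turns to the near-critical regime $k\to0$, which it leaves unresolved. On the square lattice the relevant window is $k^2=O(\delta)$, that is, $\beta=\beta_c+m\delta$.

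By Kramers–Wannier duality, a boundary correlation is the normalised partition function of an interface. Behind this question therefore lies a problem of Makarov and Smirnov [MS]: *do near-critical Ising interfaces have a scaling limit, and how is it related to the critical one?*

### Previous results

At criticality, single interfaces converge to SLE₃ and SLE₁₆/₃ [CDHKS], and the loop ensembles converge to CLE₃ [BH] and CLE₁₆/₃ [KS]. The magnetic perturbation of the spin interface was treated by Papon [Pap]. For the thermal perturbation the following was known.

* Fermionic observables and spin correlations converge; see Park [Pa] and Chelkak–Izyurov–Mahfouf [CIM].
* Garban and Kupiainen [GK] proved that *subsequential* limits of the whole FK configuration are singular with respect to the critical limit. They conjectured that the same holds for CLE₃ (§2.4 there; see also [CGS]). They also conjectured that the FK interface is absolutely continuous with respect to SLE₁₆/₃ (Conjecture 2 there).
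* Feng [Fe] proved, for a square and constant mass, that *subsequential* limits of the spin interface are equivalent to SLE₃, with densities in every $L^p$. Convergence of this curve is announced there as work in preparation.
* The preprint [OAI] proves convergence of the *single FK interface*, on isoradial lattices, to a massive SLE₁₆/₃ whose drift has locally finite energy.

To my knowledge, no proof of convergence was available for the spin interface or for either loop ensemble.

### Setting

Each site of $\delta\mathbb Z^2$ is the centre of a closed square *tile* of side $\delta$. Let $\Omega$ be a bounded Jordan domain. Let $\Omega_\delta$ be Jordan polygons made of tiles, with site sets $V_\delta$. To match the conventions of the papers we cite, the tiles are taken in $2\times2$ blocks. We assume:

* $\partial\Omega_\delta\to\partial\Omega$ uniformly, up to parametrisation;
* any two points of $\partial\Omega_\delta$ are joined by a boundary arc of length at most $C_0$ times their distance.

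We call $\Omega$ *regular* if such approximations exist. Piecewise smooth domains without cusps are regular.

Let $m:\Omega\to\mathbb R$ be bounded and continuous, extended by $0$. Give the edge $e$ the coupling
$$\beta_e=\beta_c+\delta\, m(e),\qquad \beta_c=\tfrac12\log(1+\sqrt2).$$
(The proofs are unchanged if $m$ is replaced by $m_\delta\to m$ uniformly.)

Spin interfaces run along sides of tiles with $+$ on their left, and turn left when there is a choice. We consider three boundary conditions.

* **Plus.** $\Gamma_\delta$ is the collection of all spin loops.
* **Dobrushin.** The boundary spins change sign at $a_\delta\to a$ and $b_\delta\to b\ne a$. Here $\Gamma_\delta$ consists of the chordal interface and all spin loops.
* **Free.** $\Gamma_\delta$ is the pair formed by all boundaries of $+$ clusters and all FK loops, in the Edwards–Sokal coupling.

We use the Polish metric of [BH]. Two collections are $\epsilon$-close if some of their curves can be matched, at uniform distance at most $\epsilon$ up to parametrisation, so that all unmatched curves have diameter at most $\epsilon$.

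### Results

**Theorem A (existence).** *Let $\Omega$ be regular. For each of the three boundary conditions, $\Gamma_\delta$ converges in law as $\delta\to0$. The limit $\mu_{\Omega,m}$ does not depend on the approximations. It is the weak limit*
$$\mu_{\Omega,m}=\lim_{n\to\infty}\frac{e^{\mathcal E_n}\,\mu_{\Omega,0}}{\mu_{\Omega,0}[e^{\mathcal E_n}]},$$
*where the $\mathcal E_n$ are explicit bounded functions of the critical ensemble, defined in Section 6.*

**Theorem B (conformal covariance).** *Let $\varphi:\Omega\to\Omega'$ be a conformal map between regular domains, respecting marked points if there are any. If $m,m'$ are bounded and continuous and $m=|\varphi'|\cdot m'\circ\varphi$, then $\varphi_*\mu_{\Omega,m}=\mu_{\Omega',m'}$.*

**Theorem C (equivalence and singularity).** *Let $m,m'$ be bounded and continuous.*

1. *For every $s>0$, the joint laws of the spin and FK interfaces of diameter greater than $s$, at masses $m$ and $m'$, are mutually contiguous as $\delta\to0$. This also holds for wired/free Dobrushin conditions. In particular, the limit of the spin interface is equivalent to SLE₃, and any limit of the entire FK interface is equivalent to SLE₁₆/₃.*
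2. *If $m\ne m'$, the laws of the full collection of spin interfaces under $\mu_{\Omega,m}$ and $\mu_{\Omega,m'}$ are mutually singular. In particular, nested massive CLE₃ is singular with respect to nested CLE₃.*

Finally, consider the dual Ising model on the corners of the tiles of $\Omega_\delta$, with free boundary conditions and $\tanh\beta_e^*=e^{-2\beta_e}$. Write $\langle\cdot\rangle_m$ for its expectation.

**Theorem D (boundary correlations).** *The ratio $\langle\sigma_{a_\delta}\sigma_{b_\delta}\rangle_m/\langle\sigma_{a_\delta}\sigma_{b_\delta}\rangle_0$ converges to a limit in $(0,\infty)$ that depends only on $(\Omega,a,b,m)$.*

We treat only the square lattice. We do not compute the Loewner drift, and we do not recover the $L^p$ bounds of [Fe].

### Method

As in near-critical percolation [GPS], we build the near-critical limit from the critical one. By Theorem C(2), no single density can do this.

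We cut $\Omega$ into cells of size $r$. The mass inside a cell has two effects. First, it changes the conditional law inside the cell. Large interfaces visit few boxes at every scale, and a decision-tree inequality shows that they hardly feel this change. Second, it reweights the configuration outside the cell. We show that only the first-order term of this weight matters. That term is a *critical* energy density, whose scaling limit is known.

## 2. Notation and quoted results

Distances are measured in the sup norm, and $\Lambda_\rho(x)$ is the set of sites within distance $\rho$ of $x$. The position of an edge is a fixed one of its endpoints.

Fix large constants $M$ and $L$. All sets and radii below have size at most $L$. From now on, a *mass* is any function on edges bounded by $M$. The constants $c,C>0$ and $\alpha\in(0,1)$ depend only on $M,L,C_0$ unless stated otherwise, and $\delta$ is small. We write $\operatorname{osc}=\sup-\inf$.

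Let $V$ be a finite set of sites and $\eta\in\{-1,0,1\}^{V^c}$, where $0$ means free. Keep the edges that touch $V$ and have no endpoint with $\eta=0$. The Edwards–Sokal measure $P^\eta_{V,m}$ on spins $\sigma$ and edge states $\omega$ has weight
$$\prod_{e=xy}\Big(e^{-\beta_e}\mathbf 1_{\omega_e=0}+2\sinh\beta_e\,\mathbf 1_{\omega_e=1,\ \sigma_x=\sigma_y}\Big),$$
with $\sigma=\eta$ off $V$. We omit indices when they are clear.

The *variables of* a set $\Lambda$ are the spins in $\Lambda\cap V$ and the edges touching $\Lambda\cap V$. Conditioning *outside* $\Lambda$ means conditioning on all other variables. It produces a measure of the same form on $\Lambda\cap V$, which depends only on the neighbouring spins.

For $e=xy$ and a function $u$ on edges, put
$$\varepsilon_e=\delta^{-1}\big(\sigma_x\sigma_y-2^{-1/2}\big),\qquad H(u)=\delta^2\sum_eu_e\varepsilon_e,\qquad \|u\|=\delta^2\sum_e|u_e|.$$
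Adding $u$ to the mass tilts the law of the spins by $e^{H(u)}$.

Let $s_e=\delta^{-1}\big((1+\coth\beta_e)\omega_e-1-2^{-1/2}\big)$. Then $E[s_e\mid\sigma]=\varepsilon_e$, and for any function $G(\sigma,\omega)$,
$$\frac{d}{dt}E_{m+tu}[G]=\delta^2\sum_eu_e\operatorname{Cov}_{m+tu}(G,s_e).\tag{1}$$
If $G$ depends only on spins, we may replace $s_e$ by $\varepsilon_e$.

Besides the FKG and Griffiths inequalities, we use four results.

**(I1) Crossing estimates** ([DGP, Theorem 1.3], [Pa, Theorem 1.3]). Consider FK-Ising with $|\beta-\beta_c|\le M\delta$ and any boundary conditions. For $\rho\ge20\delta$, the annulus $\Lambda_{2\rho}\setminus\Lambda_\rho$ contains an open circuit around $\Lambda_\rho$ with probability at least $c$. The same holds for dual circuits. By monotonicity in the couplings, both statements hold for every mass.

**(I2) The Ding–Song–Sun inequality** ([DSS, Theorem 1.1]). For a finite ferromagnetic Ising model, a real field $g$, a field $h$ with values in $[0,\infty]$ and any vertex $o$,
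$$\langle\sigma_o\rangle_{g+h}-\langle\sigma_o\rangle_{g-h}\le\langle\sigma_o\rangle_h-\langle\sigma_o\rangle_{-h}.$$

**(I3) Critical energy density** ([CHI, Theorem 1.3], extending [HS]). Let simply connected discrete domains converge in the Carathéodory sense to a bounded domain $D$. Let the boundary spins change sign at a fixed even number of points, converging to distinct prime ends. Then, at $m=0$, $E[\varepsilon_e]$ converges locally uniformly to a function $\langle\varepsilon(z)\rangle_D$ of the marked domain, and
$$\langle\varepsilon(z)\rangle_D=|\varphi'(z)|\,\langle\varepsilon(\varphi(z))\rangle_{\varphi(D)}\quad\text{for conformal }\varphi .$$
This function is explicit; with no marked points it equals $1/(\pi\operatorname{crad}(z,D))$. In particular
$$0\le E^+_{\Lambda_\rho(e),0}[\varepsilon_e]\le C/\rho.\tag{2}$$
In the critical full plane, $\operatorname{Cov}(\varepsilon_e,\varepsilon_f)\ge c|e-f|^{-2}$ when $|e-f|/\delta$ is large [He].

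**(I4) Critical interfaces.** At $m=0$, $\Gamma_\delta$ converges to a conformally invariant law $\mu_{\Omega,0}$, whichever turning rule is used.

* For plus conditions this is [BH, Theorem 1]. The limit is nested CLE₃, whose loops are simple and disjoint.
* For Dobrushin conditions, the chordal interface converges to SLE₃ [CDHKS], a simple curve meeting $\partial\Omega$ only at $a$ and $b$. Given the interface, the two macroscopic unexplored components have constant boundary spins and converge to Jordan domains. So [BH] applies in each.
* For free conditions, joint convergence of the FK and spin loops is proved in [KL, Section 4]. The hypothesis made there holds for FK-Ising by [KS].

## 3. Mixing estimates

**Lemma 1.** *Let $\delta\le\rho\le R$, and suppose that $\Lambda_{2\rho}(x)\subset V$ or $\rho\le20\delta$. Put $I=V\cap\Lambda_\rho(x)$. If $\eta=\eta'$ on $\Lambda_R(x)\setminus V$, then every event $\mathcal A$ depending on the spins in $I$ and the edges joining them satisfies*
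$$P^\eta_{V,m}(\mathcal A)\le\big(1+C(\rho/R)^\alpha\big)P^{\eta'}_{V,m}(\mathcal A).$$

*Proof.* Edges are independent given the spins, so it suffices to compare the laws of $\sigma_I$. Let $O$ be the set of sites outside $V\cup\Lambda_R(x)$ that are adjacent to $V$. Let $P^\pm$ have boundary spins $\pm1$ on $O$ and $\eta$ elsewhere.

By FKG, the likelihood ratios $f=P^\eta/P^-$ and $P^+/P^\eta$ of $\sigma_I$ are increasing functions. Hence
$$\frac{\max f}{\min f}\le\kappa:=\frac{q^+(1-q^-)}{q^-(1-q^+)},\qquad q^\pm=P^\pm(\sigma_I\equiv+1\mid\sigma_I\text{ is constant}).$$
As $f$ has mean one, $\kappa^{-1}\le f\le\kappa$. The same holds for $\eta'$, so it is enough to show $\kappa\le1+C(\rho/R)^\alpha$.

Conditioning $\sigma_I$ to be constant contracts $I$ to a vertex $o$. We claim that $q^\pm\in[c,1-c]$. For $\rho\le20\delta$ this holds because $o$ has bounded degree. Otherwise $|2q^\pm-1|$ is at most the magnetisation of $o$ with $+$ spins outside $\Lambda_{2\rho}(x)$. This is an FK probability of crossing the annulus, so it is at most $1-c$ by (I1).

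Now apply (I2), with $h=\infty\cdot\mathbf 1_O$ and $g$ the field created by the remaining boundary spins. It bounds $q^+-q^-$ by the FK probability that $o$ is connected to $O$. This is at most $C(\rho/R)^\alpha$, by (I1) in dyadic annuli, since deleting edges only helps dual circuits. ∎

**Lemma 2.** *If $\Lambda_R(x)\subset V$, the probability that a spin or FK interface crosses $\Lambda_R(x)\setminus\Lambda_\rho(x)$ is at most $C(\rho/R)^\alpha$.*

*Proof.* No interface crosses an open circuit. By Lemma 1 and (I1), conditionally outside $\Lambda_{4t}(x)\subset V$, there is an open circuit in $\Lambda_{2t}(x)\setminus\Lambda_t(x)$ with probability at least $c$. Apply this for $t=R/8,R/64,\dots$, and decrease $\alpha$ if necessary. ∎

Let $d_e=\max(\delta,\operatorname{dist}(e,V^c))$, and define
$$w(e,\rho)=\begin{cases}\rho^{-1}&\text{if }\rho\le d_e,\\ d_e^{\alpha-1}\rho^{-\alpha}&\text{if }\rho\ge d_e.\end{cases}$$

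Suppose $V$ is $V_\delta$ or a square box. For $\delta\le t\le\rho$, a square $B$ of side $\rho$ contains at most $C\rho t/\delta^2$ edges with $d_e\le t$. Therefore, for $|u|\le2M$,
$$\delta^2\sum_{e\in B}w(e,\rho)\le C\rho,\qquad \delta^2\sum_e|u_e|\,w(e,\rho)\le C\rho^{-1}\|u\|^\alpha.\tag{3}$$
The first bound follows by summing over dyadic $t$. For the second, use $w(e,\rho)\le C\rho^{-1}d_e^{\alpha-1}$ and split the sum at $d_e=\|u\|$.

The next lemma extends the stability of the mixing rate [DM] to variable masses and arbitrary boundary spins. Part (c) is related to the cancellation of specific heat in [Fe]. Write $j=\max(\delta,|e-f|)$.

**Lemma 3.** *The following hold for every mass $m$.*

*(a) If $\eta=\eta'$ on $\Lambda_\rho(e)\setminus V$ and $\rho\geq\delta$, then $|E^\eta_V[\varepsilon_e]-E^{\eta'}_V[\varepsilon_e]|\le Cw(e,\rho)$.*

*(b) $|\operatorname{Cov}^\eta_V(\varepsilon_e,\varepsilon_f)|\le Cw(e,j)w(f,j)$.*

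*(c) If $V,V'\supset\Lambda_R(e)$ and $R\ge10j$, then for all $\eta,\eta'$,*
$$|\operatorname{Cov}^\eta_V(\varepsilon_e,\varepsilon_f)-\operatorname{Cov}^{\eta'}_{V'}(\varepsilon_e,\varepsilon_f)|\le Cj^{-2}(j/R)^\alpha .$$

*(d) If $V$ is a square box and $d_e\ge\operatorname{diam}(V)/A$, then*
$$\operatorname{osc}_\eta\big(E^\eta_{V,m}[\varepsilon_e]-E^\eta_{V,0}[\varepsilon_e]\big)\le C(A).$$

*Proof.* Let $\theta(t)$ be the least number $\ge1$ such that
$$\operatorname{osc}_\eta E^\eta_{\Lambda_\rho(e),m}[\varepsilon_e]\le\theta(t)/\rho$$
for all edges, all masses and all $\rho\in[\delta,t]$.

*Step 1. For sets contained in a box of radius $t$, (a) holds with an extra factor $\theta=\theta(t)$, and (b)–(d) hold with an extra factor $\theta^2$.*

(a) If $\rho<d_e$, condition outside $\Lambda_\rho(e)$. If $\rho\ge d_e\ge20\delta$, the conditional mean of $\varepsilon_e$ outside $\Lambda_{d_e/4}(e)$ has oscillation at most $4\theta/d_e$. It depends on the spins in $\Lambda_{d_e/3}(e)$, so Lemma 1 gives the further factor $C(d_e/\rho)^\alpha$. If $d_e<20\delta$, apply Lemma 1 to $\varepsilon_e$ itself.

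(b), (c) For $j>10\delta$, let $\Phi_e,\Phi_f$ be the conditional means of $\varepsilon_e,\varepsilon_f$ outside $\Lambda_{j/3}(e)$ and $\Lambda_{j/3}(f)$ respectively. For $j\le10\delta$, let them be $\varepsilon_e,\varepsilon_f$. Conditional independence gives
$$\operatorname{Cov}(\varepsilon_e,\varepsilon_f)=\operatorname{Cov}(\Phi_e,\Phi_f).\tag{4}$$
Now (b) follows from (a). In (c), $\Phi_e$ and $\Phi_f$ are fixed functions of the spins in $\Lambda_{2j}(e)$, with oscillation at most $C\theta/j$. Condition outside $\Lambda_R(e)$ and apply Lemma 1.

(d) By (1), it suffices to bound $\delta^2\sum_f\operatorname{osc}_\eta\operatorname{Cov}^\eta_V(\varepsilon_e,\varepsilon_f)$ for every mass. By (c), the terms with $j\le d_e/20$ contribute at most
$$C\theta^2\delta^2\sum_{j\le d_e/20} j^{-2}(j/d_e)^\alpha\le C\theta^2 .$$
By (b) and (3), the other terms contribute at most $C(A)\theta^2$.

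*Step 2. At $m=0$ the oscillation defining $\theta$ is at most $C_1/\rho$.*

We may assume $\rho\ge20\delta$. For boundary spins $\zeta$ around $\Lambda_{\rho/4}(e)$, put
$$g(\zeta)=E^+_{\Lambda_{\rho/4}(e)}[\varepsilon_e]-E^\zeta_{\Lambda_{\rho/4}(e)}[\varepsilon_e].$$
Griffiths' comparison inequality gives $g\ge0$. By Lemma 1 and (2),
$$0\le E^\eta_{\Lambda_\rho(e)}[g]\le CE^+_{\Lambda_\rho(e)}[g]\le C_1/\rho .$$
The claim follows because $E^\eta_{\Lambda_\rho(e)}[\varepsilon_e+g]$ does not depend on $\eta$.

*Step 3. $\theta$ is bounded.*

Take $C_1\geq1$. Step 2 and the version of (d) in Step 1 give
$$\theta(t)\le C_1+C_2\,t\,\theta(t)^2.$$
The oscillation decreases as the box grows, so $\theta(t+\delta)\le2\theta(t)$. Also $\theta(\delta)\le2$. Induction in steps of $\delta$ gives $\theta(t)\le2C_1$ as long as $t\le(16C_1C_2)^{-1}$. Monotonicity of the oscillation then gives $\theta(L)\le C$. ∎

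## 4. The effect of the mass on thin observables

A *decision tree* queries variables one at a time. It chooses each query from the previous answers, and then outputs a value.

For $\rho\in\{\delta,2\delta,4\delta,\dots\}$, partition the plane into squares of side $\rho$, called *$\rho$-blocks*. Let $N_\rho$ be the number of $\rho$-blocks containing a queried variable. Given $u$, put
$$b_\rho(B)=\delta^2\sum_{e\in B}|u_e|\,w(e,\rho).$$

The following proposition is a multiscale version, for a Markov field, of an inequality of O'Donnell and Servedio [OS]; see also Schramm and Steif [SS].

**Proposition 4.** *Let $G$, with $|G|\le1$, be computed by a decision tree. Suppose the components of $V$ have diameter at most $R$, where $R\geq\delta$. Then, under any $P^\eta_{V,m}$,*
$$\Big|\delta^2\sum_eu_e\operatorname{Cov}(G,s_e)\Big|\le C\sum_{\rho\le2R}\min\Big\{\sqrt{E[N_\rho]}\,\max_Bb_\rho(B),\ \sum_Bb_\rho(B)\Big\}.$$

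*Proof.* Put $s_e^\delta=s_e$. For $\rho\ge2\delta$, let $s_e^\rho$ be the conditional mean of $s_e$ outside $\Lambda_\rho(e)$. Then
$$s_e-E[s_e]=\sum_{\rho\le2R}(s_e^\rho-s_e^{2\rho}).$$
Since $s_e^{2\rho}$ is an average of values of $s_e^\rho$, Lemma 3(a) gives $|s_e^\rho-s_e^{2\rho}|\le Cw(e,\rho)$. For $\rho=\delta$ this bound is trivial.

Fix $\rho$. For a $\rho$-block $B$, let $B^*$ be its $2\rho$-neighbourhood, and set
$$\xi_B=\delta^2\sum_{e\in B}u_e(s_e^\rho-s_e^{2\rho}).$$
Then $|\xi_B|\le Cb_\rho(B)$, which gives the second bound in the minimum. Moreover, $\xi_B$ has conditional mean zero outside $B^*$, and it depends only on variables within distance $\delta$ of $B^*$.

Split the blocks into $100$ classes so that, within a class, the sets $B^*$ are more than $3\delta$ apart. Work in one class. Let $\tau_B$ be the first time the tree queries a variable of $B^*$, with $\tau_B=\infty$ if it never does.

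For $B'\ne B$, neither of the functions
$$G\,\mathbf 1_{\tau_B=\infty},\qquad \xi_{B'}\mathbf 1_{\tau_{B'}<\tau_B<\infty}$$
depends on the variables of $B^*$. So both are orthogonal to $\xi_B$. The first fact gives $E[G\xi_B]=E[G\xi_B\mathbf 1_{\tau_B<\infty}]$. The second shows that the variables $\xi_B\mathbf 1_{\tau_B<\infty}$ are pairwise orthogonal. By Cauchy–Schwarz,
$$\Big|E\Big[G\sum_B\xi_B\Big]\Big|^2\le\sum_BE[\xi_B^2\mathbf 1_{\tau_B<\infty}]\le C\,E[N_\rho]\max_Bb_\rho(B)^2 .$$
Sum over classes and scales. ∎

For $K\ge1$, call $G$ **$K$-thin** if $|G|\le1$ and $G$ is computed by a tree such that, on every input,
$$N_\rho\le K\rho^{\alpha/2-2}\quad\text{for all }\rho\le2L.\tag{5}$$

**Corollary 5.** *Let $m$ and $m+u$ be masses. Put $\Delta=|E_{m+u}[G]-E_m[G]|$ and $\gamma=\alpha^2/8$.*

*(a) If $V=V_\delta$ and $G$ is $K$-thin, then $\Delta\le C\sqrt K\,\|u\|^\gamma$.*

*(b) Suppose the components of $V$ have diameter at most $r$, and $d_e\ge r/(2A)$ on the support of $u$, with $A\geq1$. If $G$ is $K$-thin, then $\Delta\le CA\sqrt K\,r^{\alpha/4}$.*

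*(c) Let $V$ be $V_\delta$ or a square box, and let $u$ be supported in a box of radius $r$. Suppose $|G|\le1$ and $G$ is computed by a tree with $E_{m+tu}[N_\rho]\le K(r/\rho)^{2-\alpha}$ for all $\rho\le r$ and $t\in[0,1]$. Then $\Delta\le C\sqrt K\,r$.*

*Proof.* Integrate (1) and apply Proposition 4.

(a) By (3), scale $\rho$ contributes at most $C\min\{\sqrt K\rho^{\alpha/4},\ \rho^{-1}\|u\|^\alpha\}$. Split the sum at $\rho=\|u\|^{\alpha/2}$.

(b) Only scales $\rho\le2r$ occur, and for these $b_\rho(B)\le CA\rho$.

(c) A scale $\rho\le r$ contributes at most $C\sqrt K\,r(\rho/r)^{\alpha/2}$. For $\rho>r$ we have $w(e,\rho)\le(r/\rho)^\alpha w(e,r)$, so $\sum_Bb_\rho(B)\le Cr(r/\rho)^\alpha$. ∎

Let $X^s_\delta$ be the collection of spin and FK interfaces in $\Omega_\delta$ of diameter greater than $s$.

**Lemma 6.** *Given $s,\epsilon>0$, there are a constant $K$, independent of $\delta$, and events $\mathcal A_\delta$ such that:*

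* *$P_m(\mathcal A_\delta^c)\le\epsilon$ for every mass $m$;*
* *$\mathbf 1_{\mathcal A_\delta}F(X^s_\delta)$ is $K$-thin for every function $F$ with $|F|\le1$.*

*Proof.* Let $T$ be the union of $\partial\Omega_\delta$ and a square grid of mesh $s/2$. Query all variables within $2\delta$ of $T$, and follow every interface found there. This determines $X^s_\delta$.

At most $C(s)\,t/\rho^2$ of the $\rho$-blocks lie within distance $t\ge\rho$ of $T$. By Lemma 2, a block at distance about $t$ from $T$ is queried with probability at most $C(\rho/t)^\alpha$. Summing over dyadic $t$ gives $E_m[N_\rho]\le C(s)\rho^{\alpha-2}$.

Let $\mathcal A_\delta$ be the event (5). Markov's inequality and a sum over $\rho$ give $P_m(\mathcal A_\delta^c)\le C(s)/K$. Finally, stop the tree and output $0$ whenever its next query would violate (5). ∎

## 5. Replacing the mass by a macroscopic tilt

### Schemes

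Let $A\ge1$. An **$(r,A)$-scheme** in $\Omega$ consists of:

* smooth Jordan domains $Q_i$ (*cells*) with disjoint closures, diameter at most $r$, and distance at least $5r$ from $\partial\Omega$;
* closed smooth Jordan domains $J_i\subset Q_i$ (*cores*);
* a continuous function $u=\sum_iu_i$, where $u_i\not\equiv0$ is supported in $J_i$, at distance at least $r/A$ from $\partial J_i$.

By comparing areas, there are at most $CA^2/r^2$ cells.

Any bounded continuous function $v$ is approximated by *standard schemes*, as follows. Fix an accuracy $\tau>0$. Take the squares of the $r$-grid that lie in a large compact subset of $\Omega$. In each, let $Q_i$ and $J_i$ be slightly smaller concentric squares with rounded corners. Put $u=\chi v$, where $0\le\chi\le1$ is a cutoff with $\int_\Omega(1-\chi)\le\tau$. This is possible for all small $r$, with the compact set and $A$ depending on $\tau$ but **not on $r$**.

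### Exploring a cell

The following construction resembles the flower domains of [DM]. Let $\hat J_i$ be a closed Jordan polygon of tiles whose boundary is within $O(\delta)$ of $\partial J_i$.

Reveal the spins outside $Q_i$. Continue every spin interface seen there into $Q_i$, in both directions, revealing only the spins needed for the next step. Stop a strand when it first touches $\hat J_i$, and call that point its *tip*. Let $U_i$ be the component of unrevealed tiles containing $\hat J_i$. It is simply connected, since all revealed tiles are connected to the outside.

When the tips are distinct, the boundary spins of $U_i$ change sign exactly at the tips. To see this, let $\sigma'$ be the configuration off $\hat J_i$ that agrees with $\sigma$ outside $Q_i$ and has only the interfaces already seen. Every revealed spin agrees with $\sigma'$, because each strand keeps $+$ on its left and $-$ on its right. Also, $\sigma'$ does not change across an edge with an unrevealed endpoint. So along $\partial U_i$ the sign changes only at tips, and it does change there.

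Put $U=\bigcup_iU_i$, and let $\mathcal F$ be generated by $U$ and the variables outside $U$. Each event $\{U=U_0\}$ depends only on spins outside $U_0$. Hence, given $\mathcal F$, the $U_i$ carry independent Edwards–Sokal measures. Each $U_i$, together with its boundary spins, is determined by the spins within $2\delta$ of $Q_i$.

**Proposition 7.** *Let $V=V_\delta$, with any boundary conditions. Take an $(r,A)$-scheme such that $m$ and $m+u$ are masses. Put*
$$y_i=E_m[H(u_i)\mid\mathcal F],\qquad Y=\sum_iy_i,\qquad \tilde P=\frac{e^YP_m}{E_m[e^Y]}.$$
*For small $\delta$ we have $\operatorname{osc}Y\le CA/r$, and every $K$-thin $G$ satisfies*
$$\big|E_{m+u}[G]-\tilde E[G]\big|\le e^{CA^4}\sqrt K\,r^{\alpha/4}.$$

*Proof.* Put $R=r/(2A)$. For $e$ in the support of $u_i$, the set $U_i$ always contains $\Lambda_R(e)$. So the bound on $\operatorname{osc}Y$ follows from Lemma 3(a).

*Step 1: the density on $\mathcal F$.* On $\mathcal F$, the density of $P_{m+u}$ with respect to $P_m$ is proportional to $\prod_iE_m[e^{H(u_i)}\mid\mathcal F]$. By Taylor's formula this product equals $e^{Y+Z}$, where
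$$Z=\sum_iz_i,\qquad z_i=\int_0^1(1-t)\operatorname{Var}_{m+tu}\big(H(u_i)\mid\mathcal F\big)\,dt .$$
We bound the oscillation of $z_i$, not its size. Expand the variance over pairs of edges. Use Lemma 3(c) when $j\le R/10$, and Lemma 3(b) otherwise. This gives
$$\operatorname{osc}z_i\le C\delta^4\sum_{\substack{e,f\in\operatorname{supp}u_i\\ j\le R/10}}j^{-2}(j/R)^\alpha+\frac{Cr^4}{R^2}\le CA^2r^2 .$$
Consequently $\operatorname{osc}Z\le CA^4$.

*Step 2: $Z$ is nearly constant.* By Lemma 1,
$$|\operatorname{Cov}_{m+u}(z_i,z_k)|\le CA^4r^4\min\big\{1,(r/\operatorname{dist}(Q_i,Q_k))^\alpha\big\}.$$
At most $CA^2t^2/r^2$ cells lie within distance $t\ge r$ of a given cell. Summing gives $\operatorname{Var}_{m+u}(Z)\le CA^8r^\alpha$.

On $\mathcal F$ we have $\tilde P=e^{-Z}P_{m+u}/E_{m+u}[e^{-Z}]$. So the restrictions of $\tilde P$ and $P_{m+u}$ to $\mathcal F$ are at total variation distance at most $e^{CA^4}r^{\alpha/2}$.

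*Step 3: inside the cells.* Given $\mathcal F$, the function $G$ is a $K$-thin function of the variables of $U$. Corollary 5(b), with $V=U$, gives
$$\big|E_{m+u}[G\mid\mathcal F]-E_m[G\mid\mathcal F]\big|\le CA\sqrt K\,r^{\alpha/4}.$$
Since $\tilde E[G\mid\mathcal F]=E_m[G\mid\mathcal F]$, this and Step 2 prove the proposition. ∎

### Proof of Theorem C(1)

Let $\mathcal B_\delta$ be events determined by $X^s_\delta$, with $P_m(\mathcal B_\delta)\to0$. Fix $\epsilon>0$, and take $K$ and $\mathcal A_\delta$ from Lemma 6.

Take a standard scheme for $m'-m$. Choose its accuracy first, and then $r$, so that the errors in Corollary 5(a) and Proposition 7 are each below $\epsilon$ for small $\delta$. Apply these two results to $G=\mathbf 1_{\mathcal A_\delta\cap\mathcal B_\delta}$. We get
$$P_{m'}(\mathcal B_\delta)\le3\epsilon+\tilde P(\mathcal B_\delta)\le3\epsilon+e^{CA/r}P_m(\mathcal B_\delta).$$
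Thus $P_{m'}(\mathcal B_\delta)\to0$. Exchanging $m$ and $m'$ gives mutual contiguity.

Weak limits of mutually contiguous sequences are equivalent. The statements about SLE now follow from [CDHKS]. ∎

## 6. The scaling limit

Call a collection $\Gamma$ of limiting spin interfaces *good* for a scheme if:

* inside $\Omega$, its curves are simple and disjoint;
* whenever a curve is on some $\partial Q_i$ or $\partial J_i$, it visits both sides of that boundary at arbitrarily close times.

Call the scheme *generic* if $\mu_{\Omega,0}$-almost every $\Gamma$ is good.

The first condition holds almost surely for plus and Dobrushin conditions, by (I4). It then holds for free conditions too. Indeed, it is a local property, and Lemma 1 bounds the law of the spins in an interior box by a constant times their law under plus conditions.

The second condition can be arranged for standard schemes. A continuous real function has only countably many local extreme values. So, by Fubini's theorem, almost every small dilation of the cells and cores about their centres is generic.

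Let $\Gamma$ be good. A *strand* for cell $i$ is a maximal arc of a curve, possibly a whole curve, that avoids $J_i$ and meets $Q_i^c$. Let $T_i$ be the union of $Q_i^c$ and the closures of the strands; this set is closed and connected. Let $D_i$ be the component of $T_i^c$ containing the interior of $J_i$. Mark the endpoints of the strands on $\partial J_i$, viewed as prime ends reached from inside $J_i$. There are finitely many, and they are distinct. Define
$$\mathcal E(\Gamma)=2\sum_i\int u_i(z)\,\langle\varepsilon(z)\rangle_{D_i}\,d^2z.\tag{6}$$

Its lattice counterpart is $\mathcal E_\delta=E_0[H(u)\mid\mathcal F]$, regarded as a function of the spin configuration. By (2) and Lemma 3(a), $|\mathcal E_\delta|\le CA/r$.

**Lemma 8.** *If a deterministic sequence of configurations satisfies $\Gamma_\delta\to\Gamma$, and $\Gamma$ is good, then $\mathcal E_\delta\to\mathcal E(\Gamma)$.*

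*Proof.* Fix a cell. By goodness, every strand of $\Gamma$ contains a point outside $\overline{Q_i}$. So each compact subarc of a strand is approximated by pieces of discrete strands.

Conversely, a limit of discrete strands is either a point of $Q_i^c$, or an arc of a curve that meets $Q_i^c$ and avoids the interior of $J_i$. By goodness, such an arc can meet $J_i$ only at its endpoints.

Hence the revealed set converges to $T_i$ in the Hausdorff sense, and the discrete tips converge, one to one, to the marked points. It follows that $U_i\to D_i$ in the Carathéodory sense.

Each tip is reached by a short inward path through the core. By Beurling's estimate, the image of such a path under the uniformising map has diameter tending to $0$ with the length of the path, uniformly in $\delta$. So the tips also converge as prime ends.

The marked points determine the boundary spins up to a global flip, which does not affect $\varepsilon_e$. Now apply (I3). The factor $2$ in (6) is the number of edges per site. ∎

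### Proof of Theorem A

Take any sequence of generic $(r_n,A_n)$-schemes, with functions $u^{(n)}$, such that
$$|u^{(n)}|\le M,\qquad u^{(n)}\to m\text{ in }L^1(\Omega),\qquad r_n\to0,\qquad A_n^5\le\log(1/r_n).\tag{7}$$
Standard schemes provide such sequences. Let $\mathcal E_n$ be the function (6) for the $n$-th scheme, and let $\nu_n$ be the probability measure proportional to $e^{\mathcal E_n}\mu_{\Omega,0}$.

Let $\nu_{n,\delta}$ be the law of $\Gamma_\delta$ under the corresponding lattice tilt of $P_0$. By (I4), Skorokhod's representation, Lemma 8 and bounded convergence, $\nu_{n,\delta}\to\nu_n$ as $\delta\to0$.

Let $F$ be $1$-Lipschitz with $|F|\le1$. Deleting the curves of diameter at most $\epsilon$ changes $F$ by at most $\epsilon$. Apply Lemma 6 with $s=\epsilon$. Then apply Corollary 5(a), and Proposition 7 with background mass $0$, to $\mathbf 1_{\mathcal A_\delta}F(X^\epsilon_\delta)$ and to $\mathbf 1_{\mathcal A_\delta}$. This gives
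$$\big|E_m[F(\Gamma_\delta)]-\nu_{n,\delta}[F]\big|\le4\epsilon+C\sqrt{K(\epsilon)}\,\Big(\|m-u^{(n)}\|^\gamma+e^{CA_n^4}r_n^{\alpha/4}\Big),$$
uniformly in $F$.

Let $\delta\to0$, then $n\to\infty$, then $\epsilon\to0$. In the bounded-Lipschitz metric we obtain
$$\lim_{n\to\infty}\limsup_{\delta\to0}d_{\rm BL}\big(\operatorname{Law}_m(\Gamma_\delta),\nu_n\big)=0.$$
So $(\nu_n)$ is Cauchy. It therefore converges to a probability measure $\mu_{\Omega,m}$, and the law of $\Gamma_\delta$ converges to the same limit. The measures $\nu_n$ do not involve $\Omega_\delta$, so neither does the limit. ∎

### Proof of Theorem B

Take generic standard schemes for $m$, with accuracies $\tau_n\to0$ and cutoffs $\chi_n$. Map their cells and cores by $\varphi$, and equip the images with the functions $(\chi_n\circ\varphi^{-1})\,m'$.

The map $\varphi$ is bi-Lipschitz on compact sets. So for small $r_n$ the images are $(C_nr_n,A_n')$-schemes, where $C_n$ and $A_n'$ do not depend on $r_n$. They are generic by conformal invariance of the critical law. If the $r_n$ are small enough, both sequences satisfy (7).

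By (I3), a change of variables, and the relation $m=|\varphi'|\,m'\circ\varphi$, we have $\mathcal E_n'(\varphi(\Gamma))=\mathcal E_n(\Gamma)$. Hence $\varphi_*\nu_n=\nu_n'$. Since $\varphi$ extends to a homeomorphism of the closed domains, we may pass to the limit. ∎

### Convergence of the tilt at nonzero mass

For all but countably many $s$, almost surely no limiting curve has diameter exactly $s$. Theorems A and C(1) then show that the curves of diameter greater than $s$ have equivalent laws under $\mu_{\Omega,m}$ and $\mu_{\Omega,0}$.

Goodness is a countable intersection of properties of such curves. So for a generic scheme it holds $\mu_{\Omega,m}$-almost surely. By Lemma 8, for every bounded continuous $m$,
$$\text{under }P_m,\ \ \mathcal E_\delta\ \text{ converges in law to }\ \mathcal E(\Gamma),\quad\Gamma\sim\mu_{\Omega,m}.\tag{8}$$

## 7. Singularity

From now on $y_i=E_0[H(u_i)\mid\mathcal F]$, so that $\mathcal E_\delta=\sum_iy_i$.

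**Lemma 9.** *Let $Q_i$ be a convex cell of an $(r,A)$-scheme. Let $W\Subset\Omega$ be an open square of side at most $3r$ containing $\overline{Q_i}$. For a mass $m$, let $m^W$ be $m$ set to zero on the edges touching $W$. For small $\delta$ we have $|y_i|\le C(A)r$, and*

*(a) $\big|E_m[y_i]-E_{m^W}[H(u_i)]\big|\le C(A)r^2$;*

*(b) $\operatorname{osc}E_m[\,y_i-H(u_i)\mid\text{outside }W\,]\le C(A)r^2$.*

*Proof.* The bound on $y_i$ follows from (2) and Lemma 3(a).

The variable $y_i$ is computed by querying the spins along $\partial Q_i$ and following the strands. By Lemma 2, as in the proof of Lemma 6, this tree has $E[N_\rho]\le C(r/\rho)^{2-\alpha}$ for $\rho\le 2r$ and every mass. By Corollary 5(c), switching off the mass in $W$ changes the mean of $y_i$ by at most $C(A)r^2$. This holds in $V_\delta$, and also in $W$ with any boundary spins.

Once the mass in $W$ is zero, $y_i$ and $H(u_i)$ have the same mean. This proves (a). It also gives
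$$E^\eta_{W,m}[y_i]=E^\eta_{W,0}[H(u_i)]+O(C(A)r^2),$$
and (b) follows from Lemma 3(d). ∎

**Lemma 10.** *For every compact subset of $\Omega$ there are $c,j_0,n_0>0$ such that, for every mass and every $e$ in that set,*
$$\operatorname{Cov}_m(\varepsilon_e,\varepsilon_f)\ge cj^{-2}\qquad\text{whenever }n_0\delta\le j=|e-f|\le j_0.$$

*Proof.* Let $n$ be large and $nj$ small. By Lemma 3(c), replacing $V_\delta$ by $\Lambda_{nj}(e)$ changes the covariance by at most $Cj^{-2}n^{-\alpha}$.

In this box use (4). By Lemma 3(d), replacing $\Phi_e,\Phi_f$ by their zero-mass versions changes the covariance by at most $C/j$. These versions have oscillation at most $C/j$, and they depend only on the spins along the boundaries of two squares. By Corollary 5(c), switching off the mass in the box changes their covariance by at most $Cj^{-2}\cdot nj$.

A second use of Lemma 3(c) takes us to the critical full plane. The total error is at most $Cj^{-2}(n^{-\alpha}+nj)$. Choose $n$ large and then $j_0$ small, and use the lower bound in (I3). ∎

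### Proof of Theorem C(2)

As in [NW] and [GK], we find a statistic whose mean shifts by much more than its standard deviation. Constants may now depend on $m$, $m'$ and $\Omega$.

After exchanging $m$ and $m'$ if necessary, choose a square $S$ whose concentric triple $3S$ is compactly contained in $\Omega$ and satisfies $m-m'\ge c$ on $3S$. Take $S$ small enough that Lemma 10 applies throughout $3S$.

Divide $S$ into squares of side $r$. In each, place concentrically:

* a square $W_i$ of side $3r/4$;
* a round cell and a round core, of diameters about $r/2$ and $r/4$;
* a function $0\le u_i\le1$ with $\int u_i\ge cr^2$.

Choosing the radii suitably gives a generic scheme, with $A$ an absolute constant.

*The variance.* Let $\mathcal G$ be generated by the variables outside $\bigcup_i W_i$. For either mass, write
$$\mathcal E_\delta=\sum_i\big(y_i-E[y_i\mid\mathcal G]\big)+\sum_iE[y_i-H(u_i)\mid\mathcal G]+\sum_iE[H(u_i)\mid\mathcal G].$$
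The first sum has $O(r^{-2})$ orthogonal terms of size $O(r)$, so its variance is $O(1)$. The second sum has oscillation $O(1)$, by Lemma 9(b).

In the third sum, each term has oscillation $O(r)$ by Lemma 3(a). For $i\ne k$, conditional independence shows that the covariance of two terms equals $\operatorname{Cov}(H(u_i),H(u_k))$. By Lemma 3(b), this is $O(r^4\operatorname{dist}(Q_i,Q_k)^{-2})$. Therefore
$$\operatorname{Var}(\mathcal E_\delta)\le C\log(1/r).\tag{9}$$

*The mean.* Interpolate linearly between $(m')^{W_i}$ and $m^{W_i}$, with parameter $t$. By Lemma 9(a) and (1),
$$E_m[y_i]-E_{m'}[y_i]=O(r^2)+\int_0^1\delta^4\sum_e\sum_{f\text{ not touching }W_i}u_i(e)\,(m-m')(f)\operatorname{Cov}_t(\varepsilon_e,\varepsilon_f)\,dt .$$
By Lemma 10, the edges $f\in3S$ contribute at least $cr^2\log(1/r)-Cr^2$. By Lemma 3(b) and (3), the other edges contribute $O(r^2)$. Summing over $i$ gives
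$$E_m[\mathcal E_\delta]-E_{m'}[\mathcal E_\delta]\ge c\log(1/r)-C.\tag{10}$$

*Conclusion.* For fixed $r$ the variables $\mathcal E_\delta$ are uniformly bounded. By (8), the bounds (9) and (10) hold for $\mathcal E(\Gamma)$, which is a function of the limiting spin interfaces. Chebyshev's inequality shows that the two laws are at total variation distance at least $1-C/\log(1/r)$. Let $r\to0$. ∎

## 8. Boundary correlations: proof of Theorem D

By Kramers–Wannier duality, $\langle\sigma_{a_\delta}\sigma_{b_\delta}\rangle_m$ is the ratio of the Dobrushin and plus partition functions on $V_\delta$. Put $\mathsf D_t=E^{\rm Dob}_{tm}-E^+_{tm}$. Then
$$\log\frac{\langle\sigma_{a_\delta}\sigma_{b_\delta}\rangle_m}{\langle\sigma_{a_\delta}\sigma_{b_\delta}\rangle_0}=\int_0^1\mathsf D_t[H(m)]\,dt .$$

Let $\rho_e=\max(\delta,\operatorname{dist}(e,\{a_\delta,b_\delta\}))$. If $\rho_e/\delta$ is large, the regularity of $\partial\Omega_\delta$ implies that $\Lambda_{c\rho_e}(e)$ meets at most one of the two boundary arcs. Lemma 3(a) and spin-flip symmetry then give
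$$|\mathsf D_t[\varepsilon_e]|\le Cw(e,\rho_e).$$
For bounded $\rho_e/\delta$ this bound is trivial.

Group the edges by the dyadic size of $\rho_e$, and use (3). For $|v|\le2M$ we obtain
$$|\mathsf D_t[H(v)]|\le C\sum_\rho\min\{\rho,\ \rho^{-1}\|v\|^\alpha\}\le C\|v\|^{\alpha/2}.\tag{11}$$

Take a generic standard scheme for $m$, with accuracy $\tau$. Its cells stay at a distance from $\partial\Omega$ that does not depend on $r$. So Lemma 9(b) and Lemma 1 give $|\mathsf D_t[y_i-H(u_i)]|\le C(\tau)r^{2+\alpha}$. Summing over the cells and using (11), for small $\delta$,
$$\big|\mathsf D_t[H(m)]-\mathsf D_t[\mathcal E_\delta]\big|\le C\tau^{\alpha/2}+C(\tau)r^\alpha .$$

By (8), $\mathsf D_t[\mathcal E_\delta]$ converges as $\delta\to0$, to a limit that does not depend on the approximations. Letting $r\to0$ and then $\tau\to0$ shows that the same is true of $\mathsf D_t[H(m)]$. By (11) this quantity is uniformly bounded, so dominated convergence finishes the proof. ∎
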